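\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\K{\mathbb{K}}
\def\Fp{\mathbb{F}_p}
\def\Fl{\mathbb{F}_\ell}
\def\Flb{\overline{\mathbb{F}}_\ell}
\def\Qlb{\overline{\mathbb{Q}}_\ell}
\def\tr{\mathrm{tr}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{main}{Theorem}
\newtheorem*{coro}{Corollary}
\numberwithin{equation}{section}

\title{Cusp forms on curves, commuting varieties and Maeda's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The rank two generators of the Hall algebra of a curve are unramified cusp forms, each defined over a number field. Assume the Riemann hypothesis for Dedekind zeta functions. We prove that for almost every curve of genus $g\geq 2$ over $\Fp$, and almost every unramified cusp eigenform for $PGL_2$ on it, this field has degree greater than $p^{1/(50g)}$. This is a power saving towards Maeda's conjecture for function fields. The proof rests on an unconditional theorem: the mapping class group has $\ell^{o(1)}$ orbits on the classes of absolutely irreducible representations of a surface group into $SL_2(\Fl)$.
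\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\paragraph{\textbf{0.1}} Let $X$ be a smooth projective geometrically connected curve of genus $g$ over a finite field. The finitely supported functions on the sets $Bun_rX$ of vector bundles form the Hall algebra of $X$, and this algebra is generated by the cusp forms \cite{Ka}. Schiffmann and Vasserot \cite{SV} described the part generated by the trivial form of rank one. It is a shuffle algebra which depends only on the zeta function of $X$. It is Langlands dual to the commuting varieties $\{\sum_{i=1}^g[x_i,y_i]=0\}$, which model a neighborhood of the trivial local system. The whole Hall algebra is again a shuffle algebra, with one series of generators for each cusp eigenform \cite{KSV}.

These descriptions take the set of cusp eigenforms as given. This set has an arithmetic structure of its own. The Hecke operators are integral, so each eigenform $f$ is defined over a number field $\Q(f)$, and the Galois group of $\Q$ permutes the eigenforms. In rank one the eigenforms are, up to twist, the characters of $Pic^0X$. Their fields are cyclotomic, and most of them have degree at least a fixed power of the size of the ground field. Our aim is to prove the same in rank two, where there is no formula for $\Q(f)$.

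\vspace{.1in}

\paragraph{\textbf{0.2}} For classical modular forms of level one, Maeda's conjecture \cite{HM} predicts that the eigenforms of a given weight form a single Galois orbit. See \cite{Ma} for the level aspect. Kontsevich \cite{Ko} asked for a description of the Galois action in the function field case. For the projective line with four punctures he observed numerically that the orbits tend to be as large as the symmetries allow.

Very little of this has been proved. Degrees of Hecke fields are unbounded \cite{Se2}, and forms of bounded degree are rare \cite{ST}, \cite{SZ}. The lower bounds known to us are at best logarithmic in the size of the family \cite{BM}, \cite{BPR}, except when roots of unity are forced into the field. Over function fields, Lam \cite{Lam} obtained finiteness results in this direction in genus two and for the four-punctured line.

\vspace{.1in}

\paragraph{\textbf{0.3}} We use Langlands duality modulo a prime $\ell$. Fix $g\geq2$ and let $\pi_g$ be the fundamental group of a closed oriented surface of genus $g$. We replace the commuting variety of \cite{SV} by its multiplicative form
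$$C=Hom(\pi_g,SL_2)=\Big\{(A_i,B_i)\in SL_2^{2g}\;;\;\prod_{i=1}^gA_iB_iA_i^{-1}B_i^{-1}=1\Big\}.$$
Write $\tau(n)$ for the number of divisors of $n$. Recall that $\tau(n)=n^{o(1)}$.

\begin{main}\label{T:1}
There is a constant $A=A(g)$ with the following property. For every prime $\ell$, the mapping class group has at most $\tau(\ell^2-1)^A$ orbits on the set of isomorphism classes of absolutely irreducible representations $\pi_g\to SL_2(\Fl)$.
\end{main}

The set in question has about $\ell^{6g-6}$ elements. The orbits are well understood when the genus is large compared with the finite group \cite{DT}. We need the opposite range, in which $g$ is fixed and $\ell$ grows. For the Markoff surface that range was treated in \cite{BGS} and \cite{Ch}.

Now let $p$ be a prime. A \textit{random curve} is a curve $X$ of genus $g$ over $\Fp$, chosen with probability proportional to $1/\#Aut\,X$. Write $\overline X=X\otimes\overline{\mathbb F}_p$. Let $R(X,\ell)$ be the set of isomorphism classes of continuous representations $\pi_1(X)\to GL_2(\Fl)$ which are absolutely irreducible on $\pi_1(\overline X)$, and in which the Frobenius element $Fr_x$ has determinant $p^{\deg x}$ for every closed point $x$.

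\begin{main}\label{T:2}
There is a constant $A'=A'(g)$ such that, for all primes $p$ and $\ell$ with $\ell\leq p^{1/(12g)}$, the expected cardinality of $R(X,\ell)$ is at most $\tau(\ell^2-1)^{A'}$.
\end{main}

\vspace{.1in}

\paragraph{\textbf{0.4}} Let $\Pi_X$ be the set of unramified cusp eigenforms for $PGL_2$ on $X$, up to scalars. It has $\gg p^{3g-3}$ elements. All but $O(p^g)$ of them are \textit{absolutely cuspidal}, meaning that their local system is irreducible on $\overline X$. By GRH we mean the Riemann hypothesis for the Dedekind zeta functions of number fields.

\begin{main}\label{T:3}
Assume GRH. There is a constant $B=B(g)$ such that the following holds for all large primes $p$ and all integers $1\leq K\leq p^{1/(60g)}$. With probability at least $1-(\log p)^B/K$, a random curve has fewer than $K$ Galois orbits of absolutely cuspidal forms $f\in\Pi_X$ with
$$[\Q(f):\Q]\leq p^{1/(50g)}.$$
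\end{main}

\begin{coro}
Assume GRH. With probability $1-O(1/\log p)$, a random curve $X$ has the following properties.

$(a)$ All but a proportion $O(1/p)$ of the forms $f\in\Pi_X$ satisfy $[\Q(f):\Q]>p^{1/(50g)}$.

$(b)$ The number of Galois orbits in $\Pi_X$ is $O(p^{-1/(50g)}\,\#\Pi_X)$.
\end{coro}

Theorems \ref{T:1} and \ref{T:2} are unconditional. In Theorem \ref{T:3}, GRH serves only to guarantee that a Hecke field of small degree has many primes of small norm. Our results fall short of the analogue of Maeda's conjecture, which would give degrees of order $p^{3g-3}$. We treat neither higher rank nor the tower of extensions of a fixed finite field.

\vspace{.1in}

\paragraph{\textbf{0.5}} The idea of the proof is as follows. A number field has on average one prime of degree one above each $\ell$. So each Galois orbit of cusp forms contributes on average one element to $R(X,\ell)$. Under GRH, an orbit of small size already does so for $\ell\leq p^{1/(12g)}$. Theorem \ref{T:2} then leaves room for very few such orbits. This way of counting irreducible factors is the one that Breuillard and Varj\'u \cite{BV} used for random polynomials.

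To prove Theorem \ref{T:1} we first find a simple closed curve whose image has order nearly $\ell$. Here we follow the ``middle game'' of Bourgain, Gamburd and Sarnak \cite{BGS}, which rests on a bound of Corvaja and Zannier \cite{CZ}. The powers of the Dehn twist along this curve then fill most of an algebraic curve in $C$. Next we show that a maximal subvariety filled by the orbit belongs to a fixed finite list. This step uses Goldman's twist flows, in the spirit of \cite{GX}, and counting in an ultraproduct, in the spirit of \cite{Hr}.

\vspace{.1in}

\paragraph{\textbf{0.6}} Section 1 contains the facts that we need about cusp forms and their reductions. Section 2 is independent of it and proves Theorem \ref{T:1}. The remaining statements are proved in Section 3. The constants in $O(\cdot)$ and $\ll$, and the meaning of ``large $p$'', depend only on $g$.

\section{Cusp forms on curves}

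\paragraph{\textbf{1.1.}} Let $X$ be a curve of genus $g$ over $\Fp$, with Weil numbers $\alpha_1,\dots,\alpha_{2g}$. Put $P(t)=\prod_i(1-\alpha_it)$ and $h=\#Pic^0X=P(1)=O(p^g)$. Fix a line bundle $\mathcal L_1$ of degree one.

A function $f$ on $Bun_2X$ is \textit{cuspidal} if it is orthogonal, for Green's scalar product, to all the products $1_{\mathcal L'}\cdot1_{\mathcal L}$ of two line bundles in the Hall algebra. The cuspidal functions invariant under $Pic\,X$ form a finite dimensional space, which is defined over $\Q$. The Hecke operators
$$(T_xf)(\mathcal E)=\sum_{\mathcal E'\subset\mathcal E,\ \mathcal E/\mathcal E'\simeq\mathcal O_x}f(\mathcal E')$$
are commuting self-adjoint operators on this space, with simple joint spectrum. The set of their common eigenlines is $\Pi_X$. The eigenvalues $c_x(f)$ are real algebraic integers. They generate the field $\Q(f)$, and the Galois orbit of $f$ has $[\Q(f):\Q]$ elements.

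We use the theorem of Drinfeld, see \cite{La}. Fix a prime $\ell\neq p$ and an embedding $\overline\Q\to\Qlb$. For each $f\in\Pi_X$ there is a continuous irreducible representation $\sigma_f:\pi_1(X)\to GL_2(\Qlb)$, pure of weight one, such that
\begin{equation}\label{E:Dr}
\tr\,\sigma_f(Fr_x)=c_x(f),\qquad\det\sigma_f(Fr_x)=p^{\deg x}.
\end{equation}
In particular $|c_x(f)|\leq2p^{\deg x/2}$.

\begin{lem}\label{L:cliff}
Let $\sigma$ be a continuous semisimple representation of $\pi_1(X)$ of dimension two, over $\Qlb$ or $\Flb$, which is reducible on $\pi_1(\overline X)$. Then one of the following holds:

$(a)$ $\sigma$ is a sum of two characters,

$(b)$ its restriction to $\pi_1(\overline X)$ is a sum of two distinct characters, whose lines are exchanged by $Fr_x$ whenever $\deg x$ is odd.
\end{lem}

\begin{proof}
The restriction is semisimple, because $\pi_1(\overline X)$ is normal. If it is scalar, then an eigenline of an element of degree one is stable under $\pi_1(X)$. Otherwise $\pi_1(X)$ permutes the two lines through its quotient $\widehat\Z$.
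\end{proof}

If $c_x(f)=0$ for all $x$ of odd degree, then $\sigma_f\simeq\sigma_f\otimes(-1)^{\deg}$, and $\sigma_f$ is reducible on $\pi_1(\overline X)$ by Schur's lemma. Lemma \ref{L:cliff} gives the converse. Thus absolute cuspidality is independent of $\ell$ and is preserved by the Galois action. We write $\Pi_X^{abs}$ for the set of absolutely cuspidal forms.

\vspace{.1in}

\paragraph{\textbf{1.2.}} The following estimate is classical. We only need it for the Corollary.

\begin{prop}\label{P:count}
For large $p$ we have $\#\Pi_X\gg p^{3g-3}$ and $\#(\Pi_X\setminus\Pi_X^{abs})=O(p^g)$.
\end{prop}

\begin{proof}
Let $\mathcal B$ be the set of stable bundles of rank two and determinant $\mathcal L_1$. By \cite{HN} we have
$$\#\mathcal B=\frac{P(p)-p^gP(1)}{(p-1)(p^2-1)}\sim p^{3g-3}.$$
A function on $\mathcal B$ which is invariant under the $2$-torsion of $Pic\,X$ extends to a $Pic\,X$-invariant function supported on the twists of $\mathcal B$. The extension is cuspidal if the function is orthogonal to all $\phi_{\mathcal L}$, where $\phi_{\mathcal L}(\mathcal E)$ is the number of line subbundles of $\mathcal E$ isomorphic to $\mathcal L$. On $\mathcal B$ we have $\phi_{\mathcal L}=0$ for $\deg\mathcal L>0$. Hence the $\phi_{\mathcal L}$ have the same span as the functions
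$$\#Hom(\mathcal L,\mathcal E)-1=(p-1)\sum_{D\geq0}\phi_{\mathcal L(D)}(\mathcal E).$$
By Riemann--Roch these are constant on $\mathcal B$ when $\deg\mathcal L\leq2-2g$. So
$$\#\Pi_X\geq2^{-2g}\#\mathcal B-(2g-2)h-1\gg p^{3g-3}.$$

If $f\notin\Pi_X^{abs}$, then $\sigma_f$ is as in Lemma \ref{L:cliff}$(b)$. It restricts to $\chi\oplus\chi^{-1}$, where the Frobenius takes $\chi$ to $\chi^{-1}$. It is determined by $\chi$, since its determinant is known. By class field theory there are at most $P(-1)=O(p^g)$ such characters.
\end{proof}

\vspace{.1in}

\paragraph{\textbf{1.3.}} Set $m=2g+1$ and let $X_m$ be the set of closed points of degree $m$.

\begin{lem}\label{L:sep}
Let $p$ be large and let $f\in\Pi_X^{abs}$.

$(a)$ If $f'\in\Pi_X^{abs}$ and $f'\neq f$, then $c_x(f)\neq c_x(f')$ for some $x\in X_m$.

$(b)$ There are linearly equivalent points $x,y\in X_m$ with $c_x(f)\neq c_y(f)$.
\end{lem}

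\begin{proof}
Let $\mathcal F$ be a local system on $X$ of rank at most $4$, pure of weight $0$, with no trivial constituent on $\overline X$. The trace formula and Deligne's theorem \cite{De} give
\begin{equation}\label{E:De}
\sum_{x\in X_m}\tr(Fr_x,\mathcal F)=O(p^{m/2}).
\end{equation}
We also have $\#X_m\sim p^m/m$. Put $\lambda_x=p^{-m/2}c_x(f)$ and $\lambda'_x=p^{-m/2}c_x(f')$. Applying (\ref{E:De}) to the traceless endomorphisms of $\sigma_f$, we get
\begin{equation}\label{E:ms}
\sum_{x\in X_m}\lambda_x^2=\#X_m+O(p^{m/2}).
\end{equation}

If $\sigma_f$ and $\sigma_{f'}$ are not isomorphic on $\overline X$, then $\sum\lambda_x\lambda_x'=O(p^{m/2})$. If they are, then they differ by the character $(-1)^{\deg}$, so $\lambda'_x=-\lambda_x$. In both cases $(a)$ follows from (\ref{E:ms}).

Now apply (\ref{E:De}) to $\chi\neq1$ and to $\sigma_f\otimes\chi$, suitably twisted, where $\chi$ runs over the characters of $Pic\,X/\mathcal L_1^\Z$. By Fourier inversion, each divisor class of degree $m$ contains
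$$h^{-1}\#X_m+O(p^{m/2})\gg p^{m-g}$$
points of $X_m$, and the sum of $\lambda_x$ over these points is $O(p^{m/2})$. If $\lambda_x$ were constant on each class, we would get $\lambda_x=O(p^{g-m/2})=O(p^{-1/2})$. This contradicts (\ref{E:ms}).
\end{proof}

\vspace{.1in}

\paragraph{\textbf{1.4.}} For $f\in\Pi_X^{abs}$ choose $x,y$ as in Lemma \ref{L:sep}$(b)$, and let $N_f$ be the norm of $c_x(f)-c_y(f)$ from $\Q(f)$ to $\Q$. It is a nonzero integer, and
\begin{equation}\label{E:Nf}
\log|N_f|\ll[\Q(f):\Q]\log p.
\end{equation}

\begin{lem}\label{L:red}
Let $\mathfrak l$ be a prime of $\Q(f)$ with residue field $\Fl$, where $\ell\nmid pN_f$. There is an element $\overline\sigma\in R(X,\ell)$ such that $\tr\,\overline\sigma(Fr_z)=c_z(f)\bmod\mathfrak l$ for every closed point $z$.
\end{lem}

\begin{proof}
Choose the embedding $\overline\Q\to\Qlb$ above $\mathfrak l$, and let $\overline\sigma$ be the semisimplified reduction of $\sigma_f$. Its characteristic polynomials have coefficients in $\Fl$, so it can be realized over $\Fl$ \cite[Lemme 6.13]{DS}. Suppose that it is reducible on $\pi_1(\overline X)$ over $\Flb$. In case $(a)$ of Lemma \ref{L:cliff}, the elements $Fr_x$ and $Fr_y$ have the same trace, because they have the same image in the abelianization of $\pi_1(X)$. In case $(b)$ both have trace zero, because $m$ is odd. So $\mathfrak l$ divides $c_x(f)-c_y(f)$, which contradicts $\ell\nmid N_f$.
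\end{proof}

\section{Commuting varieties over finite fields}

\paragraph{\textbf{2.1.}} Write $[a,b]=aba^{-1}b^{-1}$ and
$$\pi_g=\langle a_1,b_1,\dots,a_g,b_g\;;\;[a_1,b_1]\cdots[a_g,b_g]=1\rangle.$$
Let $\Gamma$ be the group of orientation preserving automorphisms of $\pi_g$. Its quotient by the inner automorphisms is the mapping class group \cite[Chapter 8]{FM}.

A \textit{marking} is the image of $(a_1,b_1,\dots,a_g,b_g)$ under an element of $\Gamma$. A \textit{handle} is the first pair of a marking. An element of $\pi_g$ is \textit{simple} if it is the first member of a handle. Topologically, the simple elements are the nonseparating simple closed curves.

The \textit{elementary moves} on a pair are
$$(a,b)\mapsto(a,ba^{\pm1}),\qquad(a,b)\mapsto(ab^{\pm1},b).$$
They preserve $[a,b]$, so they can be applied to any pair of a marking. We write $\sim$ for the equivalence relation that they generate. For example,
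\begin{equation}\label{E:rot}
(b^{-1},bab^{-1})\sim(a,b)\sim(aba^{-1},a^{-1}).
\end{equation}
It follows that if $(a,b)$ is a handle, then so is $(b,a^{-1})$. Thus both members of a handle are simple. We call $\gamma$ and $\gamma'$ \textit{adjacent} if there is a handle whose members are conjugate to $\gamma^{\pm1}$ and to $\gamma'^{\pm1}$ respectively. This relation is symmetric.

\begin{lem}\label{L:handle}
Let $(a_k,b_k)_k$ be a marking and let $i\neq j$. If $(a,b)\sim(a_i,b_i)$ and $(a',b')\sim(a_j,b_j)$, then $(a,b)$ and $(a,b'b)$ are handles.
\end{lem}

\begin{proof}
A cyclic permutation of the pairs of a marking is a marking. We may also replace two consecutive pairs $H,H'$ by $H',\kappa^{-1}H\kappa$, where $\kappa$ is the commutator of $H'$. By these operations and (\ref{E:rot}), we may assume that $(a_1,b_1)=(a,b)$ and $a_2^{-1}=b'$. Put $\delta=b_1a_1^{-1}b_1^{-1}a_2$. The substitution
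$$(a_1,b_1,a_2,b_2)\mapsto(a_1,\ a_2^{-1}b_1,\ \delta^{-1}a_2\delta,\ b_2\delta)$$
fixes $\delta$, so it is invertible. It also fixes $[a_1,b_1][a_2,b_2]=a_1\delta\,b_2a_2^{-1}b_2^{-1}$. So it produces a marking, whose first pair is $(a,b'b)$.
\end{proof}

\vspace{.1in}

\paragraph{\textbf{2.2.}} We view $C$ as a closed subscheme of $\mathbb A^{8g}_\Z$. For $\gamma\in\pi_g$ let $t_\gamma$ be the function $\rho\mapsto\tr\,\rho(\gamma)$ on $C$. It does not change when $\gamma$ is conjugated or inverted. Set
$$u_1=b_1,\qquad u_2=b_1a_1,\qquad u_3=a_1^{-1}.$$
Let $\mathcal S$ consist of the $8g-5$ elements
$$u_k,\quad y,\quad yu_k\qquad\big(k=1,2,3,\quad y\in\{a_i^{-1},b_i\;;\;2\leq i\leq g\}\big).$$
They are all simple, by (\ref{E:rot}) and Lemma \ref{L:handle}. Let $U\subset C$ be the open set where $\rho(a_1)$ and $\rho(b_1)$ have no common eigenline.

\begin{lem}\label{L:coord}
Let $k$ be an algebraically closed field and let $\rho\in U(k)$.

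$(a)$ The matrices $1,\rho(u_1),\rho(u_2),\rho(u_3)$ form a basis of $M_2(k)$.

$(b)$ Let $R=k$ or $R=k[\epsilon]/\epsilon^2$. If $\rho'\in C(R)$ and $t_\gamma(\rho')=t_\gamma(\rho)$ for all $\gamma\in\mathcal S$, then $\rho'$ is conjugate to $\rho$ under $GL_2(R)$.
\end{lem}

\begin{proof}
Let $A,B$ be two matrices of determinant one. By the Cayley--Hamilton identity and its polarization, the span of $1,A,B,BA$ is an algebra. Its multiplication table depends only on the traces of $A$, $B$ and $BA$. For $A=\rho(a_1)$ and $B=\rho(b_1)$ this algebra is $M_2(k)$, by Burnside's theorem. This proves $(a)$.

It also shows that the linear map sending this basis to the corresponding elements for $\rho'$ is an $R$-algebra endomorphism of $M_2(R)$. Such an endomorphism is inner. So we may assume that $\rho$ and $\rho'$ agree on $a_1$ and $b_1$. Then $\rho(y)$ and $\rho'(y)$ have the same trace pairings with a basis, so they are equal.
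\end{proof}

\vspace{.1in}

\paragraph{\textbf{2.3.}} Let $\ell\geq5$ be a prime and put $\tau=\tau(\ell^2-1)$. By an \textit{orbit} we mean an orbit of $\Gamma\times GL_2(\Fl)$ on the absolutely irreducible points of $C(\Fl)$. Two such points which are conjugate over $\Flb$ are conjugate over $\Fl$. The eigenvalues of an element of $SL_2(\Fl)$ have order dividing $\ell^2-1$. Therefore
\begin{equation}\label{E:few}
\text{the elements of $SL_2(\Fl)$ of order at most $M$ have at most $\tau M$ distinct traces.}
\end{equation}

We will use the following result of Corvaja and Zannier \cite[Corollary 2]{CZ}. An irreducible curve of bounded degree in $\mathbb G_m^2$ over $\Flb$, which is not a translate of a subtorus, has at most a constant times $\max((nn')^{1/3},nn'/\ell)$ points in $\mu_n\times\mu_{n'}$. We apply it to the curve
\begin{equation}\label{E:curve}
\alpha s+\beta s^{-1}=r+r^{-1},\qquad(\alpha,\beta)\neq(0,0),\quad\alpha\beta\neq1.
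\end{equation}
No component of this curve is a translate of a subtorus. Indeed, substitute $s=s_0v^i$ and $r=r_0v^j$ with $(i,j)\neq(0,0)$, and compare coefficients in $v$. We get $\alpha=\beta=0$ if $j=0$, and $\alpha\beta=1$ if $j\neq0$. So there is an absolute constant $C_0\geq1$ such that, for $n,n'$ prime to $\ell$, the number of solutions $(s,r)\in\mu_n\times\mu_{n'}$ of (\ref{E:curve}) is at most
\begin{equation}\label{E:CZ}
C_0\max\big((nn')^{1/3},\,nn'/\ell\big).
\end{equation}
We put $L=2C_0\tau$.

A subgroup of $SL_2$ over a field is \textit{elementary} if, over the algebraic closure, it preserves a line or an unordered pair of lines. We use the same word for a representation, or for a pair of matrices, which generates such a subgroup. A point $\rho\in C(\Fl)$ is \textit{large} if it is not elementary and if $\rho(\gamma)$ has order greater than $L^3$ for some simple $\gamma$. This property depends only on the orbit of $\rho$.

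\begin{lem}\label{L:good}
Let $\rho\in C(\Fl)$ be non-elementary, and let $\gamma$ be a simple element with $\rho(\gamma)\neq\pm1$. There is a handle $(a,b)$ such that

$(a)$ either $a=\gamma$, or $\rho(a)$ has order $\ell$,

$(b)$ $\rho(b)$ preserves neither an eigenline of $\rho(a)$ nor the set of its eigenlines.

\noindent If $\rho(a)$ has order greater than $4$, then the pair $(\rho(a),\rho(b))$ is not elementary.
\end{lem}

\begin{proof}
Choose a marking with $a_1=\gamma$. Let $\Lambda$ be the set of eigenlines of $\rho(\gamma)$. By Lemma \ref{L:handle}, the pair $(\gamma,c)$ is a handle for $c=b_1$, $c=b_ib_1$ and $c=a_i^{-1}b_1$, where $i\geq2$. These elements and $\gamma$ generate $\pi_g$. So one of the $\rho(c)$ does not preserve $\Lambda$. If it preserves no element of $\Lambda$ we are done. This is automatic when $\#\Lambda=1$.

Otherwise $\rho(\gamma)$ and $\rho(c)$ have a common eigenline and do not commute. Their eigenvalues on this line generate a finite cyclic group. By Euclid's algorithm there is a pair $(\gamma',c')\sim(\gamma,c)$ such that $\rho(\gamma')$ acts trivially on the line. The matrix $\rho(\gamma')$ is unipotent. It differs from $1$, because it does not commute with $\rho(c')$. So it has order $\ell$ and a single eigenline, and we repeat the first paragraph with $\gamma'$.

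Finally, if $\rho(a)$ has order greater than $4$, then $\rho(a)^2\neq\pm1$. So an invariant set of at most two lines consists of eigenlines of $\rho(a)$, and $(b)$ excludes such a set.
\end{proof}

\begin{prop}\label{P:small}
At most $2\tau+(\tau L^3)^{8g-5}$ orbits are not large.
\end{prop}

\begin{proof}
First let $\rho$ be neither elementary nor large. One of the generators $a_i,b_i$ has image different from $\pm1$. So the orbit of $\rho$ meets $U$, by Lemma \ref{L:good}. A point of $U$ is determined up to conjugacy by the traces $t_\gamma$ with $\gamma\in\mathcal S$. By (\ref{E:few}), each of these takes at most $\tau L^3$ values.

Now let $\rho$ be absolutely irreducible and elementary. Over $\Flb$ we may assume that its image normalizes the diagonal torus $T$ and is not contained in $T$. The mapping class group surjects onto $Sp_{2g}(\Z)$ \cite[Chapter 6]{FM}, so it is transitive on the nonzero elements of $Hom(\pi_g,\Z/2)$. Hence we may assume that $b_1$ is the only generator whose image is not in $T$. The defining relation gives $\rho(a_1)=\pm1$. After conjugation by $T$, the matrix $\rho(b_1)$ is a fixed antidiagonal matrix.

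The other generators define a surjection from $\Z^{2g-2}$ to a cyclic subgroup of $T$, whose order divides $\ell^2-1$. The mapping classes supported away from the first handle induce all of $Sp_{2g-2}(\Z)$. This group is transitive on the surjections to a given cyclic group. So there are at most $2\tau$ such orbits.
\end{proof}

\vspace{.1in}

\paragraph{\textbf{2.4.}} The next argument is adapted from \cite{BGS}.

\begin{prop}\label{P:middle}
Every large orbit contains a point $\rho$ such that the pair $(\rho(a_1),\rho(b_1))$ is not elementary and $\rho(a_1)$ has order at least $\ell/L$.
\end{prop}

\begin{proof}
Let $\rho$ be large. Among the handles $(a,b)$ with non-elementary image, choose one for which the order $n$ of $A=\rho(a)$ is maximal. By Lemma \ref{L:good} such handles exist, and we have $n>L^3$ or $n\geq\ell$.

Suppose that $n<\ell/L$. Then $A$ is semisimple and $n>L^3$. Write $A=\mathrm{diag}(s,s^{-1})$ in a basis over $\Flb$, and let $\alpha,\beta$ be the diagonal entries of $B=\rho(b)$. Since $(A,B)$ is not elementary, we have $(\alpha,\beta)\neq(0,0)$ and $\alpha\beta\neq1$. Moreover
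$$\tr(BA^k)=\alpha s^k+\beta s^{-k}.$$
If $BA^k$ has order at most $n$, then its eigenvalues lie in $\mu_{n'}$ for some divisor $n'\leq n$ of $\ell^2-1$. By (\ref{E:CZ}), the number of such $k\in\Z/n$ is at most
$$\tau C_0\max(n^{2/3},n^2/\ell)\leq n/2.$$
So some $BA^k$ has order greater than $n$. The handle $(ba^k,a^{-1})$ generates the same group as $(a,b)$, which contradicts the choice of $n$. Hence $n\geq\ell/L$, and it remains to move $(a,b)$ to $(a_1,b_1)$ by an element of $\Gamma$.
\end{proof}

\vspace{.1in}

\paragraph{\textbf{2.5.}} We pass to an ultraproduct, which spares us from tracking the degrees of varieties. Fix a sequence of primes $\ell_j\to\infty$ and a nonprincipal ultrafilter on the indices. Let $F\subset\K$ be the ultraproducts of the fields $\mathbb F_{\ell_j}\subset\overline{\mathbb F}_{\ell_j}$. The field $\K$ is algebraically closed, of characteristic zero, and has the cardinality of the continuum. So it is isomorphic to $\C$.

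An \textit{internal} subset of $F^N$ is an ultraproduct of subsets of $\mathbb F_{\ell_j}^N$. Its cardinality is a nonstandard integer. From now on $\ell$ and $\tau$ denote the nonstandard integers $(\ell_j)$ and $(\tau(\ell_j^2-1))$. We write $u\lesssim v$ if $u\leq\tau^kv$ for some ordinary integer $k$. Since $\tau\geq2$, every ordinary constant is $\lesssim1$, and so is $L$. The divisor bound shows that $\tau^k<\ell$ for every ordinary $k$. For a constructible set $W\subset\K^N$, the set $W(F)=W\cap F^N$ is internal.

\begin{lem}\label{L:dim}
Let $W\subset\K^N$ be a locally closed subset of dimension $n$.

$(a)$ We have $\#W(F)\lesssim\ell^n$.

$(b)$ Assume that $W$ is irreducible, and let $Y\subset W(F)$ be an internal set with $\#Y\gtrsim\ell^n$. Let $\varphi$ be a polynomial map with integer coefficients, and let $V$ be the closure of $\varphi(W)$. Then $\#\varphi(Y)\gtrsim\ell^{\dim V}$.
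\end{lem}

\begin{proof}
An internal map has a largest fiber. The size of its source is at most the size of this fiber times the size of its image.

For $(a)$ we may assume that $W$ is irreducible and that $n>0$. Some coordinate is not constant on $W$, and its fibers have dimension less than $n$. We conclude by induction.

For $(b)$, choose a dense open set $W'\subset W$ on which all fibers of $\varphi$ have dimension $n-\dim V$. By $(a)$, at least half of $Y$ lies in $W'$. Now apply $(a)$ to the largest fiber of $\varphi$ on $Y\cap W'$.
\end{proof}

\vspace{.1in}

\paragraph{\textbf{2.6.}} Let $(a,b)$ be the first pair of a marking and let $\rho\in C(\K)$. For $z\in SL_2(\K)$ commuting with $\rho(a)$, define $\rho_z\in C(\K)$ by replacing $\rho(b)$ with $\rho(b)z$ and keeping the values on the other members of the marking. When $z$ is a power of $\rho(a)$, this is the action of an element of $\Gamma$.

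We recall Goldman's theorem \cite{Go1}, \cite[Section 4]{Go2}. Let $\rho$ be irreducible. The quotient of the tangent space $T_\rho C$ by the tangent space to the conjugacy class is $H^1(\pi_g,\mathfrak{sl}_2)$. This space carries a symplectic form. If $t_a(\rho)\neq\pm2$, then the image in $H^1(\pi_g,\mathfrak{sl}_2)$ of the derivative of $z\mapsto\rho_z$ at $z=1$ is spanned by the vector dual to $dt_a$.

We call a subvariety of $C(\K)$ \textit{special} if it is an irreducible component of a set
$$\{\rho\;;\;t_\gamma(\rho)=v_\gamma\text{ for all }\gamma\in I\},\qquad I\subset\mathcal S,\quad v_\gamma\in\{0,2,-2\}.$$
The set $I$ may be empty. There are finitely many special subvarieties.

Let $O\subset C(F)$ be an ultraproduct of large orbits. We say that $O$ \textit{fills} an irreducible closed subvariety $V\subset C(\K)$ if $\#(O\cap V)\gtrsim\ell^{\dim V}$.

\begin{prop}\label{P:fill}
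The set $O$ fills a special subvariety.
\end{prop}

\begin{proof}
Let $\rho^0\in O$ be an ultraproduct of points given by Proposition \ref{P:middle}. The pair $(\rho^0(a_1),\rho^0(b_1))$ is not elementary. Let $V_0$ be the irreducible curve formed by the $\rho^0_z$ for the handle $(a_1,b_1)$, where $z$ runs over the identity component of the centralizer of $\rho^0(a_1)$. This component contains all nonstandard even powers of $\rho^0(a_1)$. So $O$ fills $V_0$.

The function $t_{b_1}$ is not constant on $V_0$. Indeed, if $\rho^0(a_1)$ is semisimple, it has the form $\alpha s+\beta s^{-1}$ with $(\alpha,\beta)\neq(0,0)$. Otherwise $z=1+s\nu$ with $\nu$ nilpotent, and $\tr(\rho^0(b_1)\nu)\neq0$ because $\rho^0(b_1)$ does not preserve the kernel of $\nu$.

Among the irreducible closed subvarieties which contain $V_0$ and are filled by $O$, choose one of maximal dimension $n$, and call it $V$. The open set $V\cap U$ contains $\rho^0$, so it is dense in $V$. We say that $\gamma\in\pi_g$ is \textit{active} if $t_\gamma$ is not constant on $V$. We prove that $V$ is special in five steps.

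\vspace{.05in}

\textit{Step 1: $V$ is stable under conjugation.} Apply Lemma \ref{L:dim}$(b)$ to the conjugation map on $SL_2(\K)\times V$, with $Y=SL_2(F)\times(O\cap V)$. The closure of the image is irreducible, contains $V$ and is filled by $O$. So it equals $V$.

\vspace{.05in}

\textit{Step 2: let $(a,b)$ be the first pair of a marking, with $a$ active. If $\rho\in V$ and $t_a(\rho)\neq\pm2$, then all $\rho_z$ lie in $V$.} Put
$$W=\{(\rho,z)\in V\times SL_2(\K)\;;\;t_a(\rho)\neq\pm2,\ z\rho(a)=\rho(a)z\}.$$
This is a smooth family of one-dimensional tori over a dense open subset of $V$. So $W$ is irreducible of dimension $n+1$. Let $Y\subset W(F)$ be the internal set of pairs such that $\rho\in O$ and $z$ is a nonstandard power of $\rho(a)$.

The level sets of $t_a$ in $V$ have dimension at most $n-1$. So there is an ordinary integer $k$ such that $\#(O\cap V)\geq\tau^{-k}\ell^n$, and such that the largest fiber of $t_a$ on $O\cap V$ has at most $\tau^k\ell^{n-1}$ points. Put $M=\tau^{-2k-2}\ell$. By (\ref{E:few}), there are at most
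$$\tau M\cdot\tau^k\ell^{n-1}\leq\tfrac12\#(O\cap V)$$
points $\rho\in O\cap V$ for which $t_a(\rho)$ is the trace of an element of order at most $M$. For the other points, $t_a(\rho)\neq\pm2$ and $\rho(a)$ has order greater than $M$. Hence $\#Y\gtrsim\ell^{n+1}$.

The map $(\rho,z)\mapsto\rho_z$ is given by polynomials with integer coefficients, and it sends $Y$ into $O$. By Lemma \ref{L:dim}$(b)$, the closure of its image is filled by $O$. This closure contains $V$, so it equals $V$.

\vspace{.05in}

\textit{Step 3: if $\gamma$ is adjacent to an active element, then either $\gamma$ is active or $t_\gamma=0$ on $V$.} We may assume that $\gamma=b$, with $(a,b)$ as in Step 2. For $\rho\in V$ with $t_a(\rho)\neq\pm2$ we have $t_b(\rho_z)=\alpha s+\beta s^{-1}$, where $s$ is an eigenvalue of $z$. This function of $s$ is constant only if it is zero.

\vspace{.05in}

\textit{Step 4: if $\gamma\in\mathcal S$ is not active, then the value of $t_\gamma$ on $V$ is $0$, $2$ or $-2$.} We have seen that $b_1$ is active. We have $t_{a_1}(\rho^0)\neq0$, because elements of trace zero have order $4$. So $a_1$ is active by Step 3. The pairs
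$$(a_1,u_1),\qquad(a_1,u_2),\qquad(a_1b_1a_1^{-1},u_3)$$
are all equivalent to $(a_1,b_1)$, and their first members are active. Hence each $u_k$ is adjacent to an active element. By Lemma \ref{L:handle}, so is $yu_k$ whenever $y$ is the second member of a pair equivalent to some $(a_i,b_i)$ with $i\geq2$. Step 3 applies to all these elements.

It remains to treat $a_i$ and $b_i$ for $i\geq2$. Each of them is conjugate to the first member $w$ of a pair $(w,y)\sim(a_i,b_i)$. We also have $(w,yw)\sim(a_i,b_i)$. By Lemma \ref{L:handle}, $w$ is adjacent to the six elements $u_ky$ and $u_kyw$. If one of them is active, Step 3 applies to $w$. Otherwise all six have trace zero on $V$, by the previous paragraph. Then, for $\rho\in V\cap U$, both $\rho(y)$ and $\rho(yw)$ are orthogonal to the three independent matrices $\rho(u_k)$. So they are proportional, and $\rho(w)=\pm1$.

\vspace{.05in}

\textit{Step 5: conclusion.} Let $Z\subset C_\K$ be the closed subscheme obtained by setting each $t_\gamma$ equal to its value on $V$, for $\gamma\in\mathcal S$ not active. It contains $V$. Choose a smooth point $\rho$ of $V$ which lies in $U$ and satisfies $t_\gamma(\rho)\neq\pm2$ for all active $\gamma\in\mathcal S$.

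By Step 1, the spaces $T_\rho V\subset T_\rho Z$ contain the tangent space to the conjugacy class. Let $T_V\subset T_Z$ be their images in $H^1(\pi_g,\mathfrak{sl}_2)$. Let $\mathcal D$ be the span of the linear forms $dt_\gamma$ on this space, for $\gamma\in\mathcal S$ active. By Step 2 and Goldman's theorem, $T_V$ contains the subspace dual to $\mathcal D$. Hence $\dim T_V\geq\dim\mathcal D$.

On the other hand, Lemma \ref{L:coord}$(b)$ shows that the forms $dt_\gamma$ with $\gamma\in\mathcal S$ have no common nonzero null vector in $H^1(\pi_g,\mathfrak{sl}_2)$. Those with $\gamma$ not active vanish on $T_Z$. Hence $\dim T_Z\leq\dim\mathcal D$. It follows that $\dim T_\rho Z=\dim T_\rho V=\dim V$. So $V$ is an irreducible component of $Z$, and it is special by Step 4.
\end{proof}

\vspace{.1in}

\paragraph{\textbf{2.7.}} \textit{Proof of Theorem \ref{T:1}.} Since $\tau(\ell^2-1)\geq2$, we may ignore constant factors and finitely many primes. By Proposition \ref{P:small} it is enough to bound the number of large orbits. If no exponent works, there are primes $\ell_j\to\infty$ with more than $\tau(\ell_j^2-1)^j$ large orbits. Form the ultraproduct, and let $\nu$ be the nonstandard number of large orbits. It exceeds every ordinary power of $\tau$.

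Distinct orbits are disjoint. So, by averaging, there is an ultraproduct $O$ of large orbits such that
$$\sum_V\frac{\#(O\cap V)}{\ell^{\dim V}}\ \leq\ \frac1\nu\sum_V\frac{\#V(F)}{\ell^{\dim V}}\ \lesssim\ \frac1\nu.$$
Here $V$ runs over the finite set of special subvarieties, and the last step is Lemma \ref{L:dim}$(a)$. Thus $O$ fills no special subvariety, contrary to Proposition \ref{P:fill}. \qed

\section{The sieve}

\paragraph{\textbf{3.1.}} \textit{Proof of Theorem \ref{T:2}.} Let $S$ be the scheme of tricanonically embedded smooth curves of genus $g$. It is smooth and quasi-projective over $\Z$, with geometrically connected fibers of some dimension $e$. The moduli stack of curves is its quotient by $PGL_{5g-5}$ \cite{DM}. Hence a uniformly chosen point of $S(\Fp)$ gives a random curve. Also, $\pi_1(S(\C))$ surjects onto the mapping class group. Choose an integer $N$ such that, over $\Z[1/N]$, the scheme $S$ is the complement of a relative normal crossing divisor in a smooth projective scheme.

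For a given $p$ only finitely many $\ell$ occur in the theorem, and the sets $R(X,\ell)$ are finite. So we may assume that $p$ is large. Then $p\nmid N$ and $\#S(\Fp)\geq p^e/2$. The hypothesis on $\ell$ implies that $p$ does not divide $\#GL_2(\Fl)$.

After inverting $\#GL_2(\Fl)$, there is a finite \'etale cover $S_\ell\to S$ whose fiber at a geometric point $\overline X$ is the set of classes of absolutely irreducible representations $\pi_1(\overline X)\to GL_2(\Fl)$ with trivial determinant, see \cite[Section 5]{DM}. Its degree is at most $\ell^{6g}$. Restriction to $\pi_1(\overline X)$ maps $R(X,\ell)$ to the set of rational points of the fiber over $X$. This map is at most two-to-one, by Schur's lemma and the condition on the determinant.

For a finite \'etale cover of the complement of a relative normal crossing divisor, the cohomology with finite coefficients prime to $p$ is the same in characteristics $0$ and $p$ \cite[Proposition 7.7]{EVW}. This has two consequences. First, $S_\ell\otimes\overline{\mathbb F}_p$ has at most $\tau(\ell^2-1)^A$ connected components, by Theorem \ref{T:1}. Second, the sum of its Betti numbers is $O(\ell^{6g})$, because $S(\C)$ has the homotopy type of a finite complex. The trace formula, Poincar\'e duality and Deligne's theorem \cite{De} now give
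$$\#S_\ell(\Fp)\leq\tau(\ell^2-1)^Ap^e+O(\ell^{6g}p^{e-1/2}).$$
Since $\ell^{6g}\leq p^{1/2}$, the expected cardinality of $R(X,\ell)$ is $O(\tau(\ell^2-1)^A)$. We absorb the constant by increasing the exponent. \qed

\vspace{.1in}

\paragraph{\textbf{3.2.}} Let $p$ be large and let $X$ be any curve of genus $g$ over $\Fp$. Set
$$Q=p^{1/(12g)},\qquad D=p^{1/(50g)}=Q^{6/25}.$$
Let $K\leq Q^{1/5}=p^{1/(60g)}$. Let $f_1,\dots,f_K\in\Pi_X^{abs}$ lie in distinct Galois orbits, and suppose that the fields $E_i=\Q(f_i)$ have degree at most $D$.

\begin{lem}\label{L:theta}
There are integers $n_x$, for $x\in X_m$, with the following properties. The algebraic integer $\theta_i=\sum_xn_xc_x(f_i)$ generates $E_i$. The minimal polynomials $P_i$ of the $\theta_i$ are pairwise distinct. Finally,
$$\log|\mathrm{disc}\,P_i|\ll D^2\log p,\qquad\log|\mathrm{Res}(P_i,P_j)|\ll D^2\log p\quad(i\neq j).$$
\end{lem}

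\begin{proof}
The $f_i$ have at most $KD\leq p$ conjugates in all. For two distinct conjugates $f,f'$, the linear form $\sum_xn_x(c_x(f)-c_x(f'))$ in the variables $n_x$ is nonzero, by Lemma \ref{L:sep}$(a)$. The product of these forms has degree at most $p^2$. So it does not vanish at some integer point with $0\leq n_x\leq p^2$. This gives the first two properties. Every conjugate of $\theta_i$ has absolute value at most $2p^{2+m/2}\#X_m=p^{O(1)}$, which gives the bounds.
\end{proof}

We say that a number field is \textit{well split} if it has at least $Q/(2\log Q)$ primes of degree one and norm at most $Q$. The next proposition is unconditional.

\begin{prop}\label{P:sieve}
If the fields $E_1,\dots,E_K$ are well split, then
$$\sum_{\ell\leq Q}\#R(X,\ell)\geq\frac{KQ}{3\log Q}.$$
\end{prop}

\begin{proof}
Put
$$\Delta_i=N_{f_i}\cdot\mathrm{disc}\,P_i\cdot\prod_{j\neq i}\mathrm{Res}(P_i,P_j).$$
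This is a nonzero integer. By (\ref{E:Nf}) and Lemma \ref{L:theta}, it has $O(KD^2\log p)$ prime factors. The number of primes of $E_i$ above them is
$$O(KD^3\log p)=O(Q^{23/25}\log Q).$$
So $E_i$ has at least $Q/(3\log Q)$ primes $\mathfrak l$ of degree one whose norm $\ell$ is at most $Q$ and does not divide $\Delta_i$.

Lemma \ref{L:red} attaches to each such pair $(i,\mathfrak l)$ an element $\overline\sigma\in R(X,\ell)$. We claim that $\ell$ and $\overline\sigma$ determine the pair. Indeed, they determine
$$r=\sum_xn_x\tr\,\overline\sigma(Fr_x)=\theta_i\bmod\mathfrak l,$$
which is a root of $P_i$ in $\Fl$. It is not a root of any other $P_j$, because $\ell$ does not divide the resultants. So it determines $i$. Since $\ell\nmid\mathrm{disc}\,P_i$, we then have $\mathfrak l=(\ell,\theta_i-r)$.
\end{proof}

\vspace{.1in}

\paragraph{\textbf{3.3.}} The following lemma is our only use of GRH.

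\begin{lem}\label{L:GRH}
Assume GRH. For large $p$, the fields $E_i$ are well split.
\end{lem}

\begin{proof}
Let $E$ be a number field of degree $d$ and discriminant $\Delta_E$. Under GRH, the number of its primes of norm at most $Q$ is
$$\mathrm{Li}(Q)+O\big(Q^{1/2}(\log|\Delta_E|+d\log Q)\big),$$
with an absolute constant. This is a theorem of Lagarias and Odlyzko, see \cite[Th\'eor\`eme 4]{Se1}. The discriminant of $E_i$ divides $\mathrm{disc}\,P_i$. So the error term is $O(Q^{1/2}D^2\log p)=O(Q^{49/50}\log Q)$. At most $DQ^{1/2}$ of the primes counted have degree greater than one.
\end{proof}

\noindent\textit{Proof of Theorem \ref{T:3}.} We have $\tau(\ell^2-1)\leq\tau(\ell-1)\tau(\ell+1)$. So, by Theorem \ref{T:2} and the Cauchy--Schwarz inequality, the expectation of $\sum_{\ell\leq Q}\#R(X,\ell)$ is at most
$$\sum_{n\leq Q+1}\tau(n)^{2A'}\ll Q(\log Q)^{O(1)}.$$
Suppose that $X$ has $K$ Galois orbits of absolutely cuspidal forms of degree at most $D$. Then this sum is at least $KQ/(3\log Q)$, by Proposition \ref{P:sieve} and Lemma \ref{L:GRH}. By Markov's inequality, this happens with probability at most $(\log p)^B/K$, for a suitable $B=B(g)$. \qed

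\vspace{.1in}

\noindent\textit{Proof of the Corollary.} Take $K=\lceil(\log p)^{B+1}\rceil$ in Theorem \ref{T:3}. With probability $1-O(1/\log p)$, at most $KD$ forms in $\Pi_X^{abs}$ have degree at most $D$. By Proposition \ref{P:count}, the forms of degree at most $D$ then make up a proportion
$$O\big((KD+p^g)/p^{3g-3}\big)=O(1/p)$$
of $\Pi_X$. This proves $(a)$. The other forms lie in orbits with more than $D$ elements, which proves $(b)$. \qed

\end{document}
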